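\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\be}{\mathbf e}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\Conv}{\mathop{\ast}}

\title{Discrepancy for Random Subset Sums\\ and the Moments of Hooley's $\Delta$-Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
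Hooley's function $\Delta_r(n)$ measures how tightly the factorizations of $n$ into $r$ parts can cluster. We find the asymptotics of all its moments of order greater than one. Our tool is a discrepancy theorem for random subset sums in Euclidean space, modelled on a recent argument for random linear codes. It has three consequences.
\begin{itemize}
\item For every $r\ge2$ and every real $t>1$ there is a constant $c_{r,t}>0$ with
\[
\sum_{n\le x}\Delta_r(n)^t\sim c_{r,t}\,x(\log x)^{r^t-(r-1)t-1}.
\]
The corresponding formula with weights $z^{\omega(n)}$ holds throughout the supercritical range of Hall and Tenenbaum.
\item For every $r$, the mean value of $\Delta_r$ is at most a power of $\log\log x$. Koukoulopoulos and Tao proved this for $r=2$.
\item A random Bernoulli convolution has a continuous density exactly when the geometric mean of its contraction ratios exceeds $1/2$. The best previous sufficient condition had $2/\pi$ in place of $1/2$.
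\end{itemize}
\end{abstract}

\tableofcontents

\section{Introduction}

A recurring question in multiplicative number theory is how evenly the divisors of an integer are spread on a logarithmic scale. For $r\ge2$, put
\[
\Delta_r(n)=\max_{u\in\R^{r-1}}\#\{(d_1,\dots,d_r): d_1\cdots d_r=n,\ u_j<\log d_j\le u_j+1\text{ for all }j<r\}.
\]
The function $\Delta=\Delta_2$ was introduced by Erd\H os~\cite{Erd73}. Hooley~\cite{Hoo79} showed that mean value estimates for $\Delta_r$ bear on Waring's problem and on Diophantine approximation.

Let $\tau_r(n)$ count all ordered factorizations of $n$ into $r$ parts. The pigeonhole principle gives
\[
\Delta_r(n)\ge\max\Big\{1,\ \frac{\tau_r(n)}{(2+\log n)^{r-1}}\Big\}.
\]
The two sides are traditionally compared through the weighted moments
\[
M_r(x;t,z)=\sum_{n\le x}z^{\omega(n)}\Delta_r(n)^t\qquad(t\ge1,\ z>0),
\]
where $\omega(n)$ is the number of distinct prime factors of $n$. These have a phase transition at
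\[
z_{r,t}=\frac{(r-1)t}{r^t-1}.
\]
\begin{itemize}
\item \textbf{Below the threshold.} The bound $\Delta_r\ge1$ is the stronger one. It gives $M_r\gg x(\log x)^{z-1}$.
\item \textbf{Above the threshold.} The other bound is stronger. It gives $M_r\gg x(\log x)^{zr^t-(r-1)t-1}$.
\end{itemize}
The ordinary mean value, $t=z=1$, lies on the threshold. All unweighted moments with $t>1$ lie above it.

Hall and Tenenbaum~\cite{HT86,HT88} proved that for $z\ge z_{r,t}$ the second lower bound is correct up to a factor
\begin{equation}\label{eq:HT}
\exp\big(O(\sqrt{\log\log x\,\log\log\log x})\big).
\end{equation}
For $r=2$, de la Bret\`eche and Tenenbaum~\cite{BT25b} recently reduced this factor to a power of $\log\log x$. They also obtained the true order when $t\ge2$ and $z$ is large enough. To our knowledge, the order of $\sum_{n\le x}\Delta(n)^t$ remained unknown for every $1<t<2$, and no asymptotic formula was known for any moment. We address the following question.
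\begin{quote}\em
Is the pigeonhole bound of the right order everywhere above the threshold, and do the moments obey an asymptotic formula there?
\end{quote}

\subsection{Our Contributions}

We answer both parts affirmatively. The same method also gives a result on the threshold, and one in fractal geometry.

\paragraph{Moments above the Threshold.}
\begin{theorem}[Informal; see Theorem~\ref{thm:moments}]
Let $r\ge2$, $t\ge1$ and $z>z_{r,t}$. For some constant $c>0$,
\[
M_r(x;t,z)\sim c\,x(\log x)^{zr^t-(r-1)t-1}.
\]
\end{theorem}
For example, $\sum_{n\le x}\Delta(n)^2\sim c\,x\log x$. We identify $c$ in terms of the maximum of a random continuous function built from the Poisson--Dirichlet distribution. The threshold cannot be lowered. The formula is false for $z<z_{r,t}$ because $\Delta_r\ge1$, and it is false at $t=z=1$ by~\cite{HT82}.

\paragraph{The Mean Value.}
Koukoulopoulos and Tao~\cite{KT23} showed that the mean value of $\Delta_2$ is at most a power of $\log\log x$. The exponent is known to lie between $1.353$ and $5/2$~\cite{FKT24,BT25a}. For $r\ge3$, the best bound we know of is~\eqref{eq:HT}.
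\begin{theorem}[Informal; see Theorem~\ref{thm:mean}]
For every $r\ge2$, the mean of $\Delta_r(n)$ over $n\le x$ is at most $(\log\log x)^{O_r(1)}$.
\end{theorem}
Since $\Delta_r\ge\Delta_2$, this is sharp apart from the exponent. We do not determine the exponent, and we claim no improvement for $r=2$.

\paragraph{Application to Random Bernoulli Convolutions.}
Draw independent ratios $\lambda_1,\lambda_2,\dots$ uniformly from a closed subinterval of $(0,1)$, and let $\lambda_g=\exp\E\log\lambda_1$. With the ratios fixed, consider the law of $\sum_n\pm\lambda_1\cdots\lambda_n$ for independent fair signs. Peres, Simon and Solomyak~\cite{PSS06} proved that it almost surely has an $L^2$ density if $\lambda_g>1/2$, and a continuous density if $\lambda_g>\sqrt e/2$. Baker, Koivusalo, Troscheit and Zhang~\cite{BKTZ25} lowered the second bound to $2/\pi$. We close the remaining gap.
\begin{theorem}[Informal; see Theorem~\ref{thm:bernoulli}]
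If $\lambda_g>1/2$, then almost surely this law has a H\"older continuous density, and so its support contains an interval. If $\lambda_g\le1/2$, then almost surely its support has measure zero.
\end{theorem}

\paragraph{The Method in Brief.}
Our key idea comes from the work of Doron, Leonov, Mosheiff, Navas, Resch and Ribeiro~\cite{DLM26} on random linear codes. They expose the generators of a code one at a time and trace a large deviation backward through the worst coset. Given one second-moment estimate shared by all translates, the resulting path must contain many unlikely steps. That is improbable enough to survive a union bound over all translates.

We let the logarithms of the prime factors of $n$ play the part of the generators. Two features of the argument are essential here. It applies to \emph{signed} test functions, so it can compare the density of divisors at different scales. Its failure probability is also small enough to treat \emph{all divisors} of $n$ at once.

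\subsection{Further Context and Related Work}

\paragraph{Earlier Methods for $\Delta_r$.}
Hooley bounded $\Delta_r$ by the $L^1$ norm of a Fourier transform. This loses a power of $\log x$ near the threshold, and the constant $2/\pi$ in~\cite{BKTZ25} has the same origin. The works~\cite{HT86,KT23,BT25a,BT25b} instead control high moments of the nonnegative counting function as primes are added. The decomposition in Section~\ref{sec:mean} reflects the guiding principle of~\cite{KT23}: the size of $\Delta(n)$ is governed by the scale at which the divisors of $n$ are densest.

\paragraph{Other Ideas We Use.}
Backward paths through random averaging operators also appear in Tikhomirov's work on random matrices~\cite{Tik20}. In Lemma~\ref{lem:allsubsets} we split a convolution into one factor that is spread out and another that has Fourier decay. This device is due to Shmerkin~\cite{Shm14}.

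\paragraph{Differences from the Setting of Codes.}
A random generator of a code is uniform in the ambient space. Our generators live on scales that grow geometrically, and each supplies only one dimension of randomness in $\R^{r-1}$. We deal with the second point through a chain of norms between $L^\infty$ and $L^1$.

\section{Main Results}

We first fix notation. We then state the discrepancy theorem, followed by its three applications.

\subsection{Notation and Conventions}

Put $D=r-1$. Let $\be_1,\dots,\be_D$ be the standard basis of $\R^D$, and let $\be_r=0$. We write $|x|$ for the maximum norm on $\R^D$ and $\nm g_\infty$ for the pointwise supremum of $|g|$. Set
\[
g_\eta(x)=\eta^{-D}g(x/\eta),\qquad \widehat g(\xi)=\int g(x)e^{-\ii\xi\cdot x}\,dx.
\]
The positive constants $c,C$ may change from line to line. They, and all implied constants, may depend on the parameters and test functions that a statement fixes.

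For an integer $n$, let $\nu_n$ place a unit mass at $(\log d_1,\dots,\log d_D)$ for each factorization $n=d_1\cdots d_r$. Then $\Delta_r(n)=\sup_u\nu_n(u+(0,1]^D)$, and $\nu_{mn}=\nu_m*\nu_n$ for coprime $m,n$.

\subsubsection*{A Chain of Norms}
A partition $\pi$ of $\{1,\dots,r\}$ has \emph{rank} $m$ if it has $r-m$ classes. Each class then has at most $m+1$ elements. Let $\Lambda_\pi\subseteq\Z^D$ be the group generated by the vectors $\be_j-\be_{j'}$ with $j,j'$ in the same class. For a continuous, compactly supported $F$, define
\[
F^\pi(x)=\sum_{v\in\Lambda_\pi}\ \sup_{|y|\le2m}|F(x+v+y)|,
\qquad
\nm F_{(m)}=\max_{\pi\text{ of rank }m}\ \sup_xF^\pi(x).
\]
These norms are translation invariant, monotone in $|F|$, and increasing in $m$. The first is $\nm F_{(0)}=\nm F_\infty$. We denote the last by $\nm F_*=\nm F_{(D)}$; it behaves like an $L^1$ norm. Indeed, $\sup_I|f|\le\int_I(|f|+|f'|)$ on any unit interval $I$. Using this in each variable gives, for smooth $F$,
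\begin{equation}\label{eq:sobolev}
\nm F_*\ll\sum_{\alpha\in\{0,1\}^D}\nm{\partial^\alpha F}_1
\le\operatorname{vol}(\operatorname{supp}F)^{1/2}\sum_{\alpha\in\{0,1\}^D}\nm{\partial^\alpha F}_2.
\end{equation}

\subsection{A Discrepancy Theorem for Random Subset Sums}

\begin{definition}[Splitting sequence]
Let $\cF_0\subseteq\dots\subseteq\cF_k$ be a filtration. A \emph{splitting sequence} consists of adapted real random variables $a_1,\dots,a_k$ and adapted continuous functions $F_0,\dots,F_k$ on $\R^D$ such that $F_0$ is supported in a fixed cube $[-R,R]^D$ and
\begin{equation}\label{eq:split}
|F_i(x)|\le\sum_{j=1}^r|F_{i-1}(x-a_i\be_j)|\qquad\text{for all }x\text{ and }1\le i\le k.
\end{equation}
It has \emph{spreads} $L_0,\dots,L_{k-1}>0$ if each $L_i$ is $\cF_i$-measurable and
\[
\Pr\big[a_{i+1}\in[n,n+1)\mid\cF_i\big]\le1/L_i\qquad\text{for all }n\in\Z.
\]
\end{definition}

\begin{theorem}[From average to uniform discrepancy]\label{thm:disc}
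Consider a splitting sequence as above. Let $\Theta\ge1$, and let $b\ge1$ be an integer. With probability at least $1-O_{r,R}(r^k(k/\Theta)^b)$, the following holds for all $0\le m<D$ and $0\le h\le i\le k$:
\[
\nm{F_i}_{(m)}\le r^b\Big((m+1)^{i-h}\nm{F_h}_{(m)}
+r\Theta\sum_{l=h}^{i-1}(m+1)^{i-l}\frac{\nm{F_l}_{(m+1)}}{L_l}\Big).
\]
\end{theorem}

For $r=2$ the conclusion is
\begin{equation}\label{eq:binary}
\nm{F_i}_\infty\le2^b\Big(\nm{F_h}_\infty+2\Theta\sum_{l=h}^{i-1}\frac{\nm{F_l}_*}{L_l}\Big).
\end{equation}

\subsection{Applications to Divisors and to Bernoulli Convolutions}

Let $V_1>V_2>\cdots$ have the Poisson--Dirichlet distribution with parameter $\kappa$. Thus the $V_i$ are the numbers $B_i\prod_{j<i}(1-B_j)$ in decreasing order, for independent $\mathrm{Beta}(1,\kappa)$ variables $B_i$, and $\sum V_i=1$. Given $(V_i)$, let $\mu^{(\kappa)}$ be the law of $\sum_iV_i\be_{j_i}$, where the $j_i$ are independent and uniform in $\{1,\dots,r\}$.

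\begin{theorem}[Moments above the threshold]\label{thm:moments}
Let $r\ge2$, $t\ge1$ and $z>z_{r,t}$, and put $\kappa=zr^t$. Almost surely $\mu^{(\kappa)}$ has a continuous density $f$, and $0<\E\nm f_\infty^t<\infty$. As $x\to\infty$,
\[
M_r(x;t,z)\sim\mathfrak S\,\E\nm f_\infty^t\cdot x(\log x)^{\kappa-Dt-1},
\]
where
\[
\mathfrak S=\frac1{\Gamma(\kappa)}\prod_p\Big(1-\frac1p\Big)^\kappa\Big(1+z\sum_{v\ge1}\frac{\tau_r(p^v)^t}{p^v}\Big).
\]
\end{theorem}

\begin{theorem}[The mean value]\label{thm:mean}
For every $r\ge2$ there is $C_r$ such that, for $x\ge16$,
\[
\sum_{n\le x}\Delta_r(n)\ll x(\log\log x)^{C_r}.
\]
\end{theorem}

\begin{theorem}[Random Bernoulli convolutions]\label{thm:bernoulli}
Let $\lambda_1,\lambda_2,\dots$ be independent, with a common bounded density supported in $[\lambda_-,\lambda_+]\subset(0,1)$. Put $\chi=-\E\log\lambda_1$, $\theta_0=1$ and $\theta_n=\lambda_1\cdots\lambda_n$, and let
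\[
\mu=\Conv_{n\ge0}\tfrac12(\delta_0+\delta_{\theta_n}),\qquad
\gamma_*=\frac12\Big(\frac{\log2}{\chi}-1\Big).
\]
If $\chi<\log2$, then almost surely $\mu$ has a density that lies in the H\"older class $C^\gamma$ for every non-integer $\gamma\in(0,\gamma_*)$. If $\chi\ge\log2$, then almost surely the support of $\mu$ has measure zero.
\end{theorem}

\section{Proof Overview}

We describe the argument for $r=2$ and then explain how larger $r$ enters.

\subsubsection*{Following the Larger Parent}
Multiplying $n$ by a new prime $p$ replaces a smoothed divisor count $F$ by $F+F(\cdot-\log p)$. Each value thus has two parents. Start from the maximum of the last function and always move back to the parent that is larger in absolute value.

Now read this path forward. At each step, the other parent sits at a freshly chosen random point. By Markov's inequality, its value exceeds $\Theta$ times the average with probability at most $1/\Theta$. When that happens, the value on the path at most doubles, because we followed the larger parent. There are $O(2^k)$ paths of length $k$. So for $\Theta=e^{\eps k}$, with high probability every path has only boundedly many such steps.

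\subsubsection*{Removing the Loss above the Threshold}
For a nonnegative test function this loses a factor $e^{\eps k}$, which is no better than~\eqref{eq:HT}. We therefore write the test function as a sum of mean-zero pieces, one for each scale $U$ between $1$ and $\log x$.

Only the primes with $\log p>U$ matter for the piece at scale $U$. Their number is of order $S=\log(\log x/U)$. Above the threshold, a second-moment estimate shows that this piece is smaller than the main term by a factor $e^{-cS}$ on average. The path argument makes the saving uniform, at a cost of $e^{\eps S}$. Hence the pieces form a geometric series, and the main term depends only on the few largest prime factors.

\subsubsection*{More Than Two Factors}
For $r\ge3$, the other parents lie at random points of certain lines. We bound maxima by sums along lines, sums along lines by sums along planes, and so on. This suffices above the threshold.

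On the threshold, the intermediate stages contribute as much as the last one. There we remove the constraints on $d_1,\dots,d_{r-1}$ one at a time. This needs a two-factor estimate that is valid for every divisor of $n$, and the small failure probability in Theorem~\ref{thm:disc} provides it.

\section{Every Route Has Few Hits---Proof of Theorem~\ref{thm:disc}}

We begin with the relation between consecutive norms.

\begin{lemma}\label{lem:line}
Let $\pi$ have rank $m<D$, and let $j,j'$ lie in different classes of $\pi$. For every $x$,
\[
\sum_{n\in\Z}\ \sup_{|y|\le2}F^\pi\big(x+n(\be_j-\be_{j'})+y\big)\le\nm F_{(m+1)}.
\]
\end{lemma}
\begin{proof}
Let $\pi'$ be obtained by merging the two classes. The points $\be_1,\dots,\be_r$ are affinely independent, so $\Lambda_{\pi'}=\Lambda_\pi\oplus\Z(\be_j-\be_{j'})$. Move the supremum inside the sum that defines $F^\pi$. The left side is then at most $F^{\pi'}(x)$.
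\end{proof}

\begin{definition}[Routes and hits]
A \emph{route} consists of a partition $\pi$ of rank $m<D$, a point $\zeta_0\in\Z^D$ with $|\zeta_0|\le R+2r$, and indices $j_1,\dots,j_k\in\{1,\dots,r\}$. Put $\zeta_l=\zeta_{l-1}+a_l\be_{j_l}$ and
\[
Y_l=\sum_{j\not\sim j_l}\ \sup_{|y|\le1}F_{l-1}^\pi\big(\zeta_{l-1}+a_l(\be_{j_l}-\be_j)+y\big),
\]
where $j$ runs over the indices outside the class of $j_l$. Step $l$ is a \emph{hit} if
\[
Y_l>r\Theta\nm{F_{l-1}}_{(m+1)}/L_{l-1}.
\]
\end{definition}

\begin{lemma}\label{lem:hits}
The probability that some route has at least $b$ hits is $O_{r,R}(r^k(k/\Theta)^b)$.
\end{lemma}
\begin{proof}
Fix a route. The point $\zeta_{l-1}$ and the function $F_{l-1}$ are $\cF_{l-1}$-measurable. If $a_l\in[n,n+1)$, then $a_l(\be_{j_l}-\be_j)$ is within distance $1$ of $n(\be_{j_l}-\be_j)$. Summing over $n$ and applying Lemma~\ref{lem:line}, we get
\[
\E[Y_l\mid\cF_{l-1}]\le r\nm{F_{l-1}}_{(m+1)}/L_{l-1}.
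\]
So step $l$ is a hit with conditional probability at most $1/\Theta$. This event is $\cF_l$-measurable. Therefore any $b$ given steps are all hits with probability at most $\Theta^{-b}$. There are at most $k^b$ choices of steps and $O_{r,R}(r^k)$ routes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Assume that every route has fewer than $b$ hits. Fix $h\le i$, a partition $\pi$ of rank $m$, and a point $x_i$ with $F_i^\pi(x_i)>0$. By~\eqref{eq:split},
\begin{equation}\label{eq:splitpi}
F_l^\pi(x)\le\sum_{j=1}^rF_{l-1}^\pi(x-a_l\be_j).
\end{equation}
For $l=i,i-1,\dots,1$, choose $j_l$ to maximize $F^\pi_{l-1}(x_l-a_l\be_j)$ over $j$, and set $x_{l-1}=x_l-a_l\be_{j_l}$. The values $v_l=F_l^\pi(x_l)$ satisfy
\begin{equation}\label{eq:crude}
v_l\le r\,v_{l-1}.
\end{equation}
In particular $v_0>0$, so $x_0$ lies within distance $R+2m$ of $\Lambda_\pi$. Each $F_l^\pi$ is $\Lambda_\pi$-periodic. After translating the whole path, we may thus assume $|x_0|\le R+2m$.

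Let $\zeta_0$ be $x_0$ rounded down in each coordinate, and choose $j_{i+1},\dots,j_k$ arbitrarily. This defines a route with $|x_l-\zeta_l|\le1$ for $l\le i$. Consider~\eqref{eq:splitpi} at $x=x_l$. The class of $j_l$ contributes at most $m+1$ terms, each at most $v_{l-1}$. Since $x_l-a_l\be_j=x_{l-1}+a_l(\be_{j_l}-\be_j)$, the other terms sum to at most $Y_l$. Hence, if step $l$ is not a hit,
\begin{equation}\label{eq:fine}
v_l\le(m+1)v_{l-1}+r\Theta\nm{F_{l-1}}_{(m+1)}/L_{l-1}.
\end{equation}
Start from $v_h\le\nm{F_h}_{(m)}$. Apply~\eqref{eq:crude} at the hits and~\eqref{eq:fine} at the other steps. This bounds $v_i$ by the expression in the theorem, and Lemma~\ref{lem:hits} gives the probability.
\end{proof}

\section{A Random Model for the Prime Factors}

Fix a unit $U\ge1$ and write $a_p=(\log p)/U$. Let $\cP$ be the Poisson process that has intensity $z/p$ at each point $a_p>1$. Repeated points count as distinct elements. We write $\E_z$ for expectation in this model.

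For $\cM\subseteq\cP$ and integers $0\le s\le s'$, let $\cM_{(s,s']}$ denote the points of $\cM$ in $(e^s,e^{s'}]$. The intervals $(e^s,e^{s+1}]$ are called \emph{blocks}. Note that $e^{-j}\cP_{(j,j+s]}$ has the law of $\cP_{(0,s]}$ in the model with unit $e^jU$. \emph{All estimates for the model are uniform in $U$.}

Given a weight $w\ge1$, put
\[
\nu_\cM=\Conv_{a\in\cM}\big(w\delta_0+\delta_{a\be_1}+\dots+\delta_{a\be_D}\big).
\]
We take $w=1$ unless stated otherwise. The next two lemmas are standard, and we prove them in Appendix~\ref{app}.

\begin{lemma}[Sums over primes]\label{lem:primes}
Let $s\ge0$ be an integer, let $I$ be a unit interval, and let $\theta\in\R$.
\begin{enumerate}
\item[(a)] We have $\sum_{1<a_p\le e^s}1/p=s+O(1)$ and $\sum_{e^s<a_p\le e^{s+1}}1/p\asymp1$.
\item[(b)] We have $\sum_{a_p\in I,\ a_p>e^s}1/p\ll e^{-s}$.
\item[(c)] We have $\displaystyle\sum_{1<a_p\le e^s}\frac{1-\cos\theta a_p}{p}\ge\log\frac{1+e^s|\theta|}{(1+|\theta|)^2}-O(1)$.
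\end{enumerate}
The implied constants are absolute.
\end{lemma}

\begin{lemma}[Passing to the model]\label{lem:transfer}
Fix $r,t,z$ and put $\kappa=zr^t$. Let $g$ be a bounded Borel function, let $1\le U\le\log x$, and let $S=\lfloor\log(U^{-1}\log x)\rfloor+1$. Then
\[
\sum_{n\le x}z^{\omega(n)}\nm{g(\cdot/U)*\nu_n}_\infty^t
\ll x(\log x)^{z-1}U^{\kappa-z}\,\E_z\nm{g*\nu_{\cP_{(0,S]}}}_\infty^t.
\]
\end{lemma}

By part (a), $\E_zB^{|\cP_{(s,s']}|}\asymp e^{z(B-1)(s'-s)}$ for each fixed $B\ge1$. We use this freely. We now restate Theorem~\ref{thm:disc} in terms of blocks.

\begin{lemma}[Block form]\label{lem:block}
Fix $r,z,w$, a continuous compactly supported $g$, and $A,\eps>0$. For $\cM\subseteq\cP$, write
\[
H_s=w^{-|\cM_{(0,s]}|}\,g*\nu_{\cM_{(0,s]}}.
\]
For each $S\ge1$, the following holds with probability $1-O(e^{-AS})$. We have $|\cP_{(0,S]}|\ll S$, and for all $\cM\subseteq\cP$, $0\le m<D$ and $0\le s'\le s\le S$,
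\begin{equation}\label{eq:block}
\nm{H_s}_{(m)}\ll(m+1)^{|\cM_{(s',s]}|}\nm{H_{s'}}_{(m)}
+e^{\eps S}\max_{s'\le u<s}(m+1)^{|\cM_{(u,s]}|}e^{-u}\nm{H_u}_{(m+1)}.
\end{equation}
An empty maximum is zero. In particular, taking $s'=0$,
\begin{equation}\label{eq:block0}
\nm{H_s}_{(m)}\ll e^{\eps S}\max_{0\le u\le s}(m+1)^{|\cM_{(u,s]}|}e^{-u}\nm{H_u}_{(m+1)}.
\end{equation}
\end{lemma}
\begin{proof}
Put $\eps'=\eps/r$. By Poisson tail bounds there is a constant $K$ such that, with probability $1-O(e^{-AS})$, the first $S$ blocks contain $k\le KS$ points in total and at most $\eps'S$ points each.

Condition on such block counts. List the points block by block, in random order within each block. They are then independent. By Lemma~\ref{lem:primes}(a,b), a point of the block $(e^u,e^{u+1}]$ has spread $\gg e^u$.

Fix a subset of the $k$ positions, and let $a_1,a_2,\dots$ be the points in these positions. Since $w\ge1$, the functions $F_i=w^{-i}g*\nu_{\{a_1,\dots,a_i\}}$ form a splitting sequence. Apply Theorem~\ref{thm:disc} with $\Theta=e^{\eps'S}$. Summed over all $2^k$ subsets, the failure probability is
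\[
\ll(2r)^{KS}\big(KSe^{-\eps'S}\big)^b\ll e^{-AS},
\]
provided that $b$ is a large enough constant.

If $a_{l+1}\in(e^u,e^{u+1}]$, then $L_l\gg e^u$, and~\eqref{eq:split} gives $\nm{F_l}_{(m+1)}\le r^{\eps'S}\nm{H_u}_{(m+1)}$. Finally, $k\Theta r^{\eps'S}\ll e^{\eps S}$ because $1+\log r<r$. This proves~\eqref{eq:block}.
\end{proof}

\section{Moments above the Threshold---Proof of Theorem~\ref{thm:moments}}

In this section $t\ge1$, $z>z_{r,t}$ and $\kappa=zr^t$. The hypothesis on $z$ says that
\[
\beta:=\kappa-z-Dt>0.
\]
It also gives $\kappa>Dt/(1-r^{-t})\ge r$, since $t/(1-r^{-t})$ increases with $t$. Fix $\psi\in C_c^\infty(\R^D)$ with $\int\psi=0$, and put $H_s=\psi*\nu_{\cP_{(0,s]}}$.

\subsection{Average Discrepancy via a Second Moment}

\begin{lemma}\label{lem:average}
There is $c>0$ such that $\E_z\nm{H_s}_*^t\ll e^{(\kappa-z-c)s}$ for all $s\ge0$.
\end{lemma}
\begin{proof}
Let $\sigma$ be $\nu_{\cP_{(0,s]}}$ normalized to have mass one. Weighting by $r^{t|\cP_{(0,s]}|}$ changes the parameter $z$ of the process to $\kappa$. Thus
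\[
\E_z\nm{H_s}_*^t\asymp e^{(\kappa-z)s}\,\E_\kappa\nm{\psi*\sigma}_*^t.
\]
Since $\nm{\psi*\sigma}_*\le\nm\psi_*$ and $t\ge1$, it is enough to prove $\E_\kappa\nm{\psi*\sigma}_*\ll e^{-cs}$.

The support of $\psi*\sigma$ lies in a cube of side $O(1)+\sum_{1\le u\le s}e^u|\cP_{(u-1,u]}|$. By Minkowski's inequality, its expected volume is $O(e^{Ds})$. Every derivative of $\psi$ also has integral zero. So by~\eqref{eq:sobolev} and Cauchy--Schwarz, it suffices to show that
\begin{equation}\label{eq:L2}
\E_\kappa\nm{\psi*\sigma}_2^2\ll e^{-(D+c)s}.
\end{equation}

For $\xi\in\R^D$ put $\xi_r=0$, and let $\Pi_j=\prod_{j'\ne j}(1+e^s|\xi_j-\xi_{j'}|)$. The exponential formula for Poisson processes and Lemma~\ref{lem:primes}(c) give
\begin{align*}
\E_\kappa|\widehat\sigma(\xi)|^2
&=\exp\Big(-\frac\kappa{r^2}\sum_{j=1}^r\sum_{j'\ne j}\ \sum_{1<a_p\le e^s}\frac{1-\cos((\xi_j-\xi_{j'})a_p)}p\Big)\\
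&\ll(1+|\xi|)^{2\kappa}\prod_{j=1}^r\Pi_j^{-\kappa/r^2}
\le(1+|\xi|)^{2\kappa}\sum_{j=1}^r\Pi_j^{-\kappa/r}.
\end{align*}
The last step uses the AM--GM inequality.

Choose $0<c<\min(1,\kappa/r-1)$. The transform $\widehat\psi$ vanishes at $0$ and decays rapidly, so $|\widehat\psi(\xi)|^2(1+|\xi|)^{2\kappa}\ll|\xi|^c$. For each $j$, the numbers $e^s(\xi_{j'}-\xi_j)$ with $j'\ne j$ are linear coordinates on $\R^D$. Changing to these coordinates,
\[
\int|\xi|^c\,\Pi_j^{-\kappa/r}\,d\xi\ll e^{-(D+c)s}\Big(\int_\R(1+|y|)^{c-\kappa/r}\,dy\Big)^D\ll e^{-(D+c)s}.
\]
Plancherel's theorem now gives~\eqref{eq:L2}.
\end{proof}

\subsection{Uniform Discrepancy}

\begin{lemma}\label{lem:uniform}
There is $c>0$ such that $\E_z\nm{H_S}_\infty^t\ll e^{(\beta-c)S}$ for all $S\ge1$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:block} with $g=\psi$, $w=1$ and $\cM=\cP$. We always have $\nm{H_S}_\infty\ll r^{|\cP_{(0,S]}|}$. So by Cauchy--Schwarz, the exceptional event contributes $O(1)$ to the expectation once $A$ is large. Outside that event, $D$ applications of~\eqref{eq:block0} give
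\[
\nm{H_S}_\infty\ll e^{D\eps S}\max_{S=s_0\ge s_1\ge\dots\ge s_D\ge0}\ \nm{H_{s_D}}_*\prod_{m=1}^Dm^{|\cP_{(s_m,s_{m-1}]}|}e^{-s_m}.
\]
Fix $s_1,\dots,s_D$. The factors depend on disjoint sets of blocks, so they are independent. Also,
\[
\sum_{m=1}^Ds_m=Ds_D+\sum_{m=1}^D(m-1)(s_{m-1}-s_m).
\]
By Lemma~\ref{lem:average}, the $t$-th moment of the expression inside the maximum is therefore
\[
\ll\exp\Big((\beta-c)s_D+\sum_{m=1}^D\beta_m(s_{m-1}-s_m)\Big),\qquad\beta_m=z(m^t-1)-(m-1)t.
\]
The function $m\mapsto\beta_m$ is convex, with $\beta_1=0$ and $\beta_r=\beta$. Hence $\beta_m\le\beta-\beta/D$ for $1\le m\le D$. The exponent is thus at most $(\beta-c')S$, where $c'=\min(c,\beta/D)$. Sum over the at most $(S+1)^D$ choices of $(s_m)$, and take $\eps=c'/(2Dt)$.
\end{proof}

\subsection{The Asymptotic Formula}

Let $\varrho(n)=z^{\omega(n)}\tau_r(n)^t$. Write $\E^x$ for the average over $n\le x$ with weights proportional to $\varrho(n)$. Let $v_1\ge v_2\ge\cdots$ be the numbers $\log p/\log x$ for the prime factors $p$ of $n$, listed with multiplicity and followed by zeros. We use two known facts.
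\begin{itemize}
\item By the Selberg--Delange theorem~\cite[Chapter II.5]{Ten15}, $\sum_{n\le x}\varrho(n)\sim\mathfrak S\,x(\log x)^{\kappa-1}$.
\item By a theorem of Elboim and Gorodetsky~\cite{EG24}, for each fixed $J$ the law of $(v_1,\dots,v_J)$ under $\E^x$ converges to that of the Poisson--Dirichlet vector $(V_1,\dots,V_J)$ with parameter $\kappa$.
\end{itemize}
Both apply because $\varrho$ is nonnegative and multiplicative, $\varrho(p)=\kappa$, and $\varrho(p^v)\le(v+1)^{O(1)}$.

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Put $X=\log x$ and $\mu=\mu^{(\kappa)}$. Let $\mu_n$ be the image of $\nu_n/\tau_r(n)$ under $u\mapsto u/X$. Fix $\phi\in C_c^\infty(\R^D)$ with $\int\phi=1$.

\emph{Fine scales.} The function $\psi(u)=\operatorname{div}(u\phi(u))$ has integral zero, and
\[
\phi_{\eta'}-\phi_\eta=\int_{\eta'}^\eta\psi_y\,\frac{dy}y.
\]
For $1/X\le\eta\le1$ and $U=\eta X$, we have $\nm{\mu_n*\psi_\eta}_\infty=\eta^{-D}\nm{\psi(\cdot/U)*\nu_n}_\infty/\tau_r(n)$. In Lemma~\ref{lem:transfer} we then have $e^S\asymp1/\eta$. That lemma and Lemma~\ref{lem:uniform} yield
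\[
\E^x\nm{\mu_n*\psi_\eta}_\infty^t\ll\eta^{-Dt}\,X^{z-\kappa}(\eta X)^{\kappa-z}\,\eta^{-(\beta-c)}=\eta^c.
\]
By Minkowski's inequality,
\begin{equation}\label{eq:cauchy}
\E^x\nm{\mu_n*(\phi_{\eta'}-\phi_\eta)}_\infty^t\ll\eta^c\qquad(1/X\le\eta'\le\eta\le1).
\end{equation}

\emph{Coarse scales.} We claim that for each fixed $g\in C_c^\infty(\R^D)$,
\begin{equation}\label{eq:coarse}
\E^x\nm{\mu_n*g}_\infty^t\longrightarrow\E\nm{\mu*g}_\infty^t.
\end{equation}
Let $\Phi_J(v)$ be the supremum norm of the convolution of $g$ with the law of $\sum_{i\le J}v_i\be_{j_i}$. This is a bounded continuous function of $(v_1,\dots,v_J)$. With probability $1-o(1)$ we have $v_1>\dots>v_{J+1}$, so the $J$ largest prime factors divide $n$ exactly once. The other prime factors move each point by at most $1-v_1-\dots-v_J$. As $g$ is Lipschitz,
\[
\big|\nm{\mu_n*g}_\infty-\Phi_J(v)\big|\ll1-v_1-\dots-v_J.
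\]
The same inequality holds for $\mu$ and $(V_i)$. Letting $x\to\infty$ and then $J\to\infty$ proves~\eqref{eq:coarse}.

\emph{The limit.} By~\eqref{eq:cauchy} and~\eqref{eq:coarse}, $\E\nm{\mu*(\phi_{\eta'}-\phi_\eta)}_\infty^t\ll\eta^c$ whenever $0<\eta'\le\eta\le1$. So $\mu*\phi_{2^{-j}}$ converges uniformly, almost surely and in $t$-th mean. Its limit $f$ is a continuous density for $\mu$, and so does not depend on $\phi$. Moreover, $0<\E\nm f_\infty^t<\infty$.

Now take $\eta'=1/X$ and $\eta=2^{-j}$ in~\eqref{eq:cauchy}, and take $g=\phi_\eta$ in~\eqref{eq:coarse}. Letting $x\to\infty$ and then $j\to\infty$, we obtain
\begin{equation}\label{eq:smooth}
\E^x\Big(\frac{X^D\nm{\nu_n*\phi}_\infty}{\tau_r(n)}\Big)^t=\E^x\nm{\mu_n*\phi_{1/X}}_\infty^t\longrightarrow\E\nm f_\infty^t.
\end{equation}

Finally, given $\eps>0$, choose nonnegative $\phi^\pm\in C_c^\infty$ of integral one with
\[
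(1-\eps)\phi^-\le\mathbf 1_{[-1,0)^D}\le(1+\eps)\phi^+.
\]
We have $\Delta_r(n)=\nm{\nu_n*\mathbf 1_{[-1,0)^D}}_\infty$. So~\eqref{eq:smooth} implies $\E^x(X^D\Delta_r(n)/\tau_r(n))^t\to\E\nm f_\infty^t$. Multiplying by $X^{-Dt}\sum_{n\le x}\varrho(n)$ gives the theorem.
\end{proof}

\section{The Mean Value---Proof of Theorem~\ref{thm:mean}}\label{sec:mean}

In this section $z=1$. For a finite collection $\cM$ of points and $w\ge1$, define
\[
Z_w(s,s')=Z_w(s,s')(\cM)=w^{|\cM_{(s,s']}|}e^{-(w-1)(s'-s)}.
\]
For a nonnegative function $Y$ on finite collections and $q\ge0$, define
\[
T_q[Y](\cA)=\sup_{u\in\R^q}\sum Y(\cM).
\]
The sum runs over the ordered partitions $\cA=\cM\sqcup\cA_1\sqcup\dots\sqcup\cA_q$ in which, for each $j$, the sum of the points of $\cA_j$ lies in $(u_j,u_j+1]$. Clearly $T_{q+1}[Y]\le T_q[T_1[Y]]$.

\begin{proposition}\label{prop:mean}
For all $q\ge0$ and $w\ge1$ there is $C$ such that, for $S\ge1$,
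\[
\E\,T_q[Z_w(0,S)](\cP_{(0,S]})\ll S^C.
\]
\end{proposition}

Theorem~\ref{thm:mean} follows from the case $q=D$, $w=1$. Indeed, apply Lemma~\ref{lem:transfer} with $t=U=1$ and $g=\mathbf 1_{[-1,0)^D}$.

The proposition will follow from a bound for $T_1$ that holds on all subsets of $\cP$. For the rest of the section we work on the real line. Thus $\nu_\cM=\Conv_{a\in\cM}(w\delta_0+\delta_a)$, and Lemma~\ref{lem:block} is used with $r=2$. Fix a nonnegative $\phi\in C_c^\infty(\R)$ of integral one that is positive on $[-1,1]$, and put $\psi=\phi-\phi_e$.

\subsection{Average Discrepancy for All Subsets}

\begin{lemma}\label{lem:allsubsets}
Fix $w\ge1$ and $A>0$. There are $c>0$ and $w'\in[1,w+1]$ such that, for each $l\ge0$, with probability $1-O(e^{-Al})$ every $\cM\subseteq\cP_{(0,l]}$ satisfies
\[
e^{-wl}\nm{\psi*\nu_\cM}_*\ll e^{-cl}\max_{0\le s\le l}Z_{w+1}(0,s)Z_{w'}(s,l).
\]
\end{lemma}
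\begin{proof}
We may assume that $l$ is large. Write $\sigma_\cM$ for $\nu_\cM$ normalized to have mass one. The left side equals $Z_{w+1}(0,l)\nm{\psi*\sigma_\cM}_*$. Put
\[
\gamma=\log(1+1/w),\qquad\alpha=\tfrac13(w+1-1/\gamma).
\]
Since $w<1/\gamma<w+1$, we have $0<\alpha<1/3$.

\emph{Step 1: Fourier decay.} Let $N$ be a large constant integer, and suppose that $e^{-l/N}\le|\xi|\le e^{l/N}$. By Lemma~\ref{lem:primes}(a,c), for $1\le n<N$,
\[
\sum_{1<a_p\le e^l}\frac{\cos n\xi a_p}p\le\log\frac{(1+n|\xi|)^2}{n|\xi|}+O(1)\le\frac lN+O_N(1).
\]
Expanding the square, we deduce that
\[
\sum_{1<a_p\le e^l}\frac1p\,\Big|\frac1N\sum_{n=0}^{N-1}e^{\ii n\xi a_p}\Big|^2\le\frac{3l}N.
\]
The square is at least $1/4$ when $|e^{\ii\xi a_p}-1|\le1/N$. So the number of such points in $\cP_{(0,l]}$ is Poisson with mean at most $12l/N$. It is at least $\alpha l$ with probability at most $(12e/(N\alpha))^{\alpha l}$. We choose $N$ to make this at most $e^{-(A+3)l}$.

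Take a union bound over a net of at most $e^{3l}$ values of $\xi$ with spacing at most $e^{-l}/(2N)$. With probability at least $1-e^{-Al}$, for every $\xi$ in the range, fewer than $\alpha l$ points $a\in\cP_{(0,l]}$ satisfy $|e^{\ii\xi a}-1|\le1/(2N)$.

Assume this event, and note that $|w+e^{\ii\theta}|^2=(w+1)^2-w|e^{\ii\theta}-1|^2$. If $\cM''\subseteq\cP_{(0,l]}$ has at least $2\alpha l$ points, then $|\widehat\sigma_{\cM''}(\xi)|$ is exponentially small in $l$ throughout the range. Outside the range, $(1+\xi^2)|\widehat\psi(\xi)|\ll e^{-l/N}$. So for some $c_0>0$ and all such $\cM''$,
\begin{equation}\label{eq:decay}
(1+\xi^2)^2|\widehat\psi(\xi)|^2|\widehat\sigma_{\cM''}(\xi)|^2\ll e^{-c_0l}\qquad\text{for all }\xi\in\R.
\end{equation}
Put $\delta=\min(\alpha,c_0/4)$. We also assume the event of Lemma~\ref{lem:block} for $g=\phi$, $S=l$ and $\eps=\delta$.

\emph{Step 2: Subsets with enough large points.} Suppose that
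\begin{equation}\label{eq:regular}
|\cM_{(s,l]}|\ge(w+1)(l-s)-\delta l\qquad\text{for all }0\le s\le l.
\end{equation}
Then $|\cM|\ge2\alpha l+l/\gamma$. Let $\cM''$ consist of the $\lceil2\alpha l\rceil$ smallest points of $\cM$, and let $\cM'$ be the rest. For each $u$, the collection $\cM'_{(u,l]}$ equals either $\cM_{(u,l]}$ or $\cM'$. In both cases
\[
u+\gamma|\cM'_{(u,l]}|\ge(1-\delta)l-1.
\]
Apply~\eqref{eq:block0} to $\cM'$. Here $H_u=e^{\gamma|\cM'_{(0,u]}|}\,\phi*\sigma_{\cM'_{(0,u]}}$, so
\[
\nm{\phi*\sigma_{\cM'}}_\infty\ll e^{\delta l}\max_{0\le u\le l}e^{-u-\gamma|\cM'_{(u,l]}|}\ll e^{-(1-2\delta)l}.
\]
The same bound therefore holds for the $\sigma_{\cM'}$-measure of any unit interval. Consequently,
\[
\int\frac{|\widehat\sigma_{\cM'}(\xi)|^2}{1+\xi^2}\,d\xi=\pi\iint e^{-|x-y|}\,d\sigma_{\cM'}(x)\,d\sigma_{\cM'}(y)\ll e^{-(1-2\delta)l}.
\]
The support of $\psi*\sigma_\cM$ has length $O(le^l)$. Combining~\eqref{eq:sobolev}, Plancherel's theorem and~\eqref{eq:decay}, we find
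\[
\nm{\psi*\sigma_\cM}_*^2\ll le^l\cdot e^{-c_0l}\cdot e^{-(1-2\delta)l}\ll e^{-c_0l/3}.
\]
This gives the claim, using the term $s=l$.

\emph{Step 3: The remaining subsets.} Put $\theta=\delta/(w+1)$ and $w'=(w+1)e^{-\theta}\ge1$. If~\eqref{eq:regular} fails at $s$, then the inequality $1-e^{-\theta}\ge\theta-\theta^2/2$ gives
\[
\frac{Z_{w+1}(s,l)}{Z_{w'}(s,l)}=\exp\big(\theta|\cM_{(s,l]}|-(w+1)(1-e^{-\theta})(l-s)\big)\le\exp\Big(-\frac{\delta^2l}{2(w+1)}\Big).
\]
The claim then follows from the trivial bound $\nm{\psi*\sigma_\cM}_*\le\nm\psi_*$.
\end{proof}

\subsection{Uniform Bounds for All Subsets}

\begin{lemma}\label{lem:twopart}
Fix $w\ge1$ and $A>0$. There are constants $C$ and $w'\in[1,w+1]$, and events $\cB_{j,l}$ for $j,l\ge0$, with the following properties. The event $\cB_{j,l}$ depends only on $\cP_{(j,j+l]}$ and has probability $O(e^{-Al})$. For every $S\ge1$ and every $\cM\subseteq\cP_{(0,S]}$,
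\[
T_1[Z_w(0,S)](\cM)\ll S^C\,\Xi\,Y(\cM),
\]
where
\[
\Xi=\sum_{j+l\le S}\mathbf 1_{\cB_{j,l}}\,2^{|\cP_{(j,j+l]}|},\qquad
Y=\sum_{0\le s\le l\le S}Z_{w+1}(0,s)Z_{w'}(s,l)Z_w(l,S).
\]
\end{lemma}
\begin{proof}
Take $c$ and $w'$ from Lemma~\ref{lem:allsubsets}, applied with $2A$. For $l\ge1$, let $\cB_{0,l}$ be the event that at least one of the following fails:
\begin{itemize}
\item the conclusion of Lemma~\ref{lem:block} for $g=\psi$ and $\eps=c/2$, with $l$ in place of $S$;
\item the conclusion of Lemma~\ref{lem:allsubsets} at every length $u$ with $\lfloor l/2\rfloor\le u<l$.
\end{itemize}
Let $\cB_{0,0}$ be the sure event, so that $\Xi\ge1$. Define $\cB_{j,l}$ in the same way for the process $e^{-j}\cP_{(j,j+l]}$. The probability bound follows from the two lemmas.

We first show that
\begin{equation}\label{eq:piece}
e^{-(w-1)S}\nm{\psi*\nu_\cM}_\infty\ll S^C\,Y(\cM)\sum_{l\le S}\mathbf 1_{\cB_{0,l}}\,2^{|\cP_{(0,l]}|}.
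\end{equation}
Define $H_l$ as in Lemma~\ref{lem:block} with $g=\psi$, and put $X_l=Z_w(0,S)\nm{H_l}_\infty$. The left side of~\eqref{eq:piece} is $X_S$. Suppose that $l\le S$ and that $\cB_{0,l}$ does not occur. For $\lfloor l/2\rfloor\le u<l$ we then have
\[
Z_w(0,S)\,e^{-u}\nm{H_u}_*=Z_w(u,S)\,e^{-wu}\nm{\psi*\nu_{\cM_{(0,u]}}}_*\ll e^{-cu}\,Y(\cM).
\]
Since $l\le2u+1$, inequality~\eqref{eq:block} gives
\[
X_l\ll X_{\lfloor l/2\rfloor}+Y(\cM).
\]
Start at $l=S$ and halve $l$ until $\cB_{0,l}$ occurs. This takes at most $1+\log_2S$ steps, each costing a constant factor. At the final value of $l$, use $\nm{H_l}_\infty\ll2^{|\cP_{(0,l]}|}$ and $Z_w(0,S)\le Y$. This proves~\eqref{eq:piece}.

Now $T_1[Z_w(0,S)](\cM)\ll e^{-(w-1)S}\nm{\phi*\nu_\cM}_\infty$, and
\[
\phi=\phi_{e^S}+\sum_{0\le j<S}\psi_{e^j}.
\]
The first term contributes $O(Z_{w+1}(0,S))=O(Y)$. For the others, we bound the effect of the first $j$ blocks by their total mass:
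\[
e^{-(w-1)S}\nm{\psi_{e^j}*\nu_\cM}_\infty\le Z_{w+1}(0,j)\cdot e^{-(w-1)(S-j)}\nm{\psi*\nu_{e^{-j}\cM_{(j,S]}}}_\infty.
\]
Apply~\eqref{eq:piece} to $e^{-j}\cP_{(j,S]}$. After multiplication by $Z_{w+1}(0,j)$, the terms of the function $Y$ for that process become the terms of $Y$ with $s\ge j$. Summing over $j$ finishes the proof.
\end{proof}

\subsection{Removing the Constraints One at a Time}

\begin{proof}[Proof of Proposition~\ref{prop:mean}]
We induct on $q$, for all $w\ge1$ together. For $q=0$ the expectation is $\E Z_w(0,S)\asymp1$.

Assume the result for $q$, and fix $w$. Put $B=w+1+q$ and $\cA=\cP_{(0,S]}$. Lemma~\ref{lem:twopart}, with $A=4B^2$, gives
\begin{equation}\label{eq:peel}
T_{q+1}[Z_w(0,S)](\cA)\ll S^C\,\Xi\,T_q[Y](\cA).
\end{equation}

We first remove $\Xi$. All the weights in $Y$ lie in $[1,w+1]$. So adding a point to $\cA$ never decreases $T_q[Y]$, and multiplies it by at most $B$. With $\cA'=\cP_{(j,j+l]}$, it follows that
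\[
T_q[Y](\cA)\le B^{|\cA'|}\,T_q[Y](\cA\setminus\cA').
\]
The last factor is independent of $\cA'$, and its mean is at most $\E T_q[Y](\cA)$. By Cauchy--Schwarz,
\[
\E\big[\mathbf 1_{\cB_{j,l}}(2B)^{|\cA'|}\big]\ll e^{(4B^2-1-A)l/2}\le1.
\]
Summing over $j$ and $l$, we get $\E[\Xi\,T_q[Y](\cA)]\ll S^2\,\E T_q[Y](\cA)$.

It remains to bound $\E T_q[Y'](\cA)$ for each of the $O(S^2)$ terms
\[
Y'=Z_{w+1}(0,s)Z_{w'}(s,l)Z_w(l,S)
\]
of $Y$. Put $k=|\cA|$, and consider a partition whose vector of sums lies in a given unit box. The contribution of $\cP_{(l,S]}$ to this vector lies in a fixed box of side $(k+1)e^l$. Once that part of the partition is chosen, the contribution of $\cP_{(s,l]}$ lies in a fixed box of side $(k+1)e^s$. Once both are chosen, the contribution of $\cP_{(0,s]}$ lies in a fixed unit box. Hence
\begin{align*}
T_q[Y'](\cA)\le(k+2)^{2q}\,&T_q[Z_{w+1}(0,s)](\cP_{(0,s]})\cdot T_q[Z_{w'}(0,l-s)](e^{-s}\cP_{(s,l]})\\
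&\cdot T_q[Z_w(0,S-l)](e^{-l}\cP_{(l,S]}).
\end{align*}
The three factors $T_q$ are independent. Each has mean $O(S^C)$ by the induction hypothesis, and an empty range gives the factor $1$. This handles the event $k\le KS$ for any constant $K$. On the event $k>KS$ we use $T_q[Y'](\cA)\le B^k$, which contributes $O(1)$ to the mean when $K$ is large. Together with~\eqref{eq:peel}, this completes the induction.
\end{proof}

\section{Random Bernoulli Convolutions---Proof of Theorem~\ref{thm:bernoulli}}

Suppose first that $\chi\ge\log2$. For each $k$, the support of $\mu$ is covered by $2^k$ intervals of length $O(\theta_k)$. The sequence $\log(2^k\theta_k)$ is a nondegenerate random walk with nonpositive drift. So almost surely $\liminf2^k\theta_k=0$, and the support has measure zero.

Now let $\chi<\log2$. Fix an integer $N\ge\log2/\log(1/\lambda_+)$. Choose $\phi\in C_c^\infty(\R)$ with $\int\phi=1$ and $\int u^j\phi(u)\,du=0$ for $1\le j\le N$. Put $f_k=\mu*\phi_{\theta_k}$.

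\begin{lemma}\label{lem:increments}
For each integer $m\ge0$, almost surely
\[
\nm{(f_{k+1}-f_k)^{(m)}}_\infty\le e^{-(\gamma_*-m)\chi k+o(k)}\qquad(k\to\infty).
\]
\end{lemma}
\begin{proof}
Fix $\eps>0$. For each $k$, we expose the generators from the smallest to the largest. Put $\cF_i=\sigma(\lambda_{k-i+1},\dots,\lambda_{k+1})$ and
\[
a_i=\theta_{k-i}/\theta_k,\qquad F_0=(\phi_{\lambda_{k+1}}-\phi)^{(m)},\qquad F_i=F_{i-1}+F_{i-1}(\cdot-a_i).
\]
We have $a_0=1$ and $a_{i+1}=a_i/\lambda_{k-i}$, and $1/\lambda_{k-i}$ has bounded density. So this is a splitting sequence with $r=2$ and spreads $L_i\gg a_i$. The factors of $\mu$ with $n\ge k$ form a probability measure, and therefore
\begin{equation}\label{eq:rescale}
\nm{(f_{k+1}-f_k)^{(m)}}_\infty\le2^{-k}\theta_k^{-m-1}\nm{F_k}_\infty.
\end{equation}

We next bound the second moments. By the Riemann--Lebesgue lemma,
\[
\E\big[|1+e^{\ii\xi a_{i+1}}|^2\mid\cF_i\big]\le2e^\eps
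\]
whenever $|\xi|a_i$ exceeds a constant depending on $\eps$. The left side is always at most $4$. Since $a_i\ge\lambda_+^{-i}$, our choice of $N$ gives
\[
\E\Big[\prod_{l=1}^i|1+e^{\ii\xi a_l}|^2\ \Big|\ \cF_0\Big]\ll(2e^\eps)^i(1+|\xi|^{-N}).
\]
Uniformly in $\lambda_{k+1}$, the transform $\widehat F_0$ is $O(|\xi|^N)$ and decays rapidly. Hence $\E(\nm{F_i}_2^2+\nm{F_i'}_2^2)\ll(2e^\eps)^i$.

Almost surely, the following three statements hold for all large $k$.
\begin{itemize}
\item For all $i\le k$, we have $\nm{F_i}_2^2+\nm{F_i'}_2^2\le2^ie^{2\eps k}$. This follows from Markov's inequality and Borel--Cantelli.
\item Inequality~\eqref{eq:binary} holds with $\Theta=e^{\eps k}$ and $b=\lceil2/\eps\rceil$. Indeed, the failure probabilities $O(2^kk^be^{-2k})$ are summable.
\item For all $n\le k$, we have $|\log\theta_n+\chi n|\le\eps k$, by the law of large numbers. In particular, $a_i\ge e^{\chi i-2\eps k}$.
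\end{itemize}
The support of $F_i$ has length $O(a_i)$. So~\eqref{eq:sobolev} and the inequality $2e^{-\chi}>1$ give
\[
\nm{F_i}_*/L_i\ll a_i^{-1/2}\,2^{i/2}e^{\eps k}\le(2e^{-\chi})^{k/2}e^{2\eps k}.
\]
By~\eqref{eq:binary} with $h=0$, we get $\nm{F_k}_\infty\ll(2e^{-\chi})^{k/2}e^{4\eps k}$. Insert this into~\eqref{eq:rescale}, and let $\eps\to0$ along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bernoulli}]
Write $\gamma=m+\alpha<\gamma_*$, with $m$ an integer and $0<\alpha<1$. The $\alpha$-H\"older seminorm of a function $g^{(m)}$ is at most $2\nm{g^{(m)}}_\infty^{1-\alpha}\nm{g^{(m+1)}}_\infty^\alpha$. So by Lemma~\ref{lem:increments}, almost surely
\[
\nm{f_{k+1}-f_k}_{C^\gamma}\le e^{-(\gamma_*-\gamma)\chi k+o(k)}.
\]
Thus $f_k$ converges in $C^\gamma$. It also converges to $\mu$ as a distribution, so the limit is the density of $\mu$.
\end{proof}

\appendix
\section{Deferred Proofs}\label{app}

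\begin{proof}[Proof of Lemma~\ref{lem:primes}]
By the prime number theorem there is a number $c_U$ such that, uniformly in $U,v\ge1$,
\begin{equation}\label{eq:pnt}
\sum_{a_p\le v}\frac1p=\log v+c_U+O\big((Uv)^{-2}\big).
\end{equation}
This gives (a), except for the lower bound on a single block when $Ue^s$ is bounded. That case follows from Bertrand's postulate.

The sum in (b) is at most $(Ue^s)^{-1}\sum_{\log p\in UI}(\log p)/p$. By Mertens' theorem, this is at most $(Ue^s)^{-1}(U+O(1))\ll e^{-s}$.

For (c), put $v_0=\max(1,|\theta|)$, so that $1+|\theta|v_0\le(1+|\theta|)^2$. If $e^s\le v_0$, the logarithm in (c) is nonpositive and there is nothing to prove. Otherwise, discard the primes with $a_p\le v_0$. Partial summation with~\eqref{eq:pnt} shows that the remaining sum equals
\[
\int_{v_0}^{e^s}\frac{1-\cos\theta v}v\,dv+O\Big(1+\frac{|\theta|}{v_0}\Big)=\log\frac{1+|\theta|e^s}{1+|\theta|v_0}+O(1).
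\]
Here we used $\int_0^y(1-\cos v)\,dv/v=\log(1+y)+O(1)$ for $y\ge0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
Let $h(n)$ denote the summand, and let $\varrho(n)=z^{\omega(n)}\tau_r(n)^t$. The measure $\nu_m$ has mass $\tau_r(m)$, so $h(mn)\le\varrho(m)h(n)$ for coprime $m,n$.

For $n\le x$ we have $\log x\le x/n+\sum_{p^v\|n}\log p^v$. Chebyshev's bound gives $\sum_{p^v\le y}\varrho(p^v)\log p^v\ll y$. Therefore
\[
\log x\sum_{n\le x}h(n)\le x\sum_{n\le x}\frac{h(n)}n+\sum_{n\le x}h(n)\sum_{p^v\le x/n}\varrho(p^v)\log p^v\ll x\sum_{n\le x}\frac{h(n)}n.
\]

Write $n=n_1n_2$, where $n_2$ is the product of the primes with $\log p>U$ that divide $n$ exactly once. Over all possible $n_1$,
\[
\sum_{n_1}\frac{\varrho(n_1)}{n_1}\ll\prod_{\log p\le U}\Big(1+\frac\kappa p\Big)\ll U^\kappa.
\]
Every prime factor $p$ of $n_2$ satisfies $1<a_p\le e^S$. By Lemma~\ref{lem:primes}(a), the event $\cP_{(0,S]}=\{a_p:p\mid n_2\}$ has probability $\asymp e^{-zS}z^{\omega(n_2)}/n_2$. On this event, $\nm{g*\nu_{\cP_{(0,S]}}}_\infty=\nm{g(\cdot/U)*\nu_{n_2}}_\infty$. Hence
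\[
\sum_{n_2}\frac{h(n_2)}{n_2}\ll e^{zS}\,\E_z\nm{g*\nu_{\cP_{(0,S]}}}_\infty^t.
\]
The lemma follows because $e^S\asymp U^{-1}\log x$.
\end{proof}

\end{document}
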